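# Entropy decay, uniformly in the number of particles, for Kac's hard-sphere process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that relative entropy decays exponentially along Kac's three-dimensional hard-sphere process, with constants independent of the number $N$ of particles, for every initial law of finite entropy. No symmetry, chaos, moment or smoothness assumption is made. The result holds for collision rates $|v_i-v_j|^\alpha$ with $0<\alpha\le2$ and fails for $\alpha=0$. Letting $N\to\infty$ gives an entropy contraction with universal constants for the nonlinear Boltzmann equation, derived from the particle system as Kac intended. We also show that the worst-case total variation mixing time of the hard-sphere process is of order $\log N$.

## 1. Introduction

For $N\ge2$ let $\sigma_N$ be the uniform probability on
$$\mathcal S_N=\Big\{v\in(\mathbb R^3)^N:\ \sum v_i=0,\ \sum|v_i|^2=N\Big\}.$$
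Put $r_{ij}=|v_i-v_j|$. A collision of $i$ and $j$ with parameter $\omega\in S^2$ replaces $v_i,v_j$ by
$$v_i'=\tfrac12(v_i+v_j+r_{ij}\omega),\qquad v_j'=\tfrac12(v_i+v_j-r_{ij}\omega).$$
A prime on a function means evaluation after the collision. The Kac process [1] has generator
$$LF=\frac2{N-1}\sum_{i<j}r_{ij}^\alpha\int_{S^2}b\Big(\omega\cdot\frac{v_i-v_j}{r_{ij}}\Big)(F'-F)\,d\omega .$$
Here $d\omega$ is the uniform probability, and we assume $\int b\,d\omega=1$ and $b\ge b_0>0$. **Hard spheres** are the case $\alpha=1$, $b\equiv1$.

The operator $L$ is bounded and self-adjoint on $L^2(\sigma_N)$. A probability density evolves by $F_t=e^{tL}F_0$. Its entropy and entropy production are
$$H(F)=\int F\log F\,d\sigma_N,\qquad D(F)=-\int LF\,\log F\,d\sigma_N .$$

### Previous results

Kac wanted to deduce the relaxation rate of the Boltzmann equation from an $N$-independent rate for this process.

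*Spectral gap.* A uniform gap was proved for the one-dimensional model by Janvresse [2] and computed in [3]. Carlen, Carvalho and Loss [4] proved it for three-dimensional hard spheres. The $L^2$ norm of a chaotic density is typically exponentially large in $N$, so the gap gives relaxation only at times of order $N$. Entropy grows linearly in $N$ and is the quantity suited to Kac's program [6, 11].

*Entropy production.* For the one-dimensional model, Villani [5] proved $D\ge\frac2{N-1}H$ for constant rates, and an $N$-independent inequality for the nonphysical quadratic rates. Following [6, 7], Gao, Wang and Xia [8] showed that $2/(N-1)$ is optimal. Carlen, Carvalho and Einav [9] obtained uniform inequalities for restricted classes of densities in that model. For hard spheres, the inequality $D\ge\lambda H$ (Cercignani's conjecture) is false already for the Boltzmann equation [10].

*Uniform relaxation.* Mischler and Mouhot [11] obtained $N$-independent, slower than exponential, relaxation estimates for suitably prepared chaotic data; see also [12]. Their argument goes from the Boltzmann equation to the particles. For the Boltzmann equation itself, exponential convergence in weighted $L^1$ and total variation norms is due to Mouhot [13] and Lu and Mouhot [14].

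*Mixing.* For the one-dimensional constant-rate walk, Pillai and Smith [15] proved mixing in $\Theta(N\log N)$ collisions. Jain and Mizgerd [16] proved cutoff from a coordinate vector.

### New results

**Theorem 1.** *Let $0<\alpha\le2$ and $\beta=(4-\alpha^2)/(2\alpha)$. There is $\lambda=\lambda(\alpha,b_0)>0$ such that for every $N\ge2$, every probability density $F_0$ on $\mathcal S_N$ of finite entropy, and every $t\ge0$,*
$$H(F_t)\le \exp\big(-\lambda\min\{t,t^{1+\beta}\}\big)\,H(F_0).$$
*In particular, $H(F_t)\le e^{-\lambda t}H(F_0)$ for $t\ge1$.*

Linearizing at $F_0=1$ recovers the uniform spectral gap for these kernels. From [4] our proof uses only the case $N=3$.

Let $M(v)=(3/2\pi)^{3/2}e^{-3|v|^2/2}$ and $H(f|M)=\int f\log(f/M)\,dv$.

**Theorem 2.** *Let $f_0$ be a probability density on $\mathbb R^3$ with mean zero, $\int|v|^2f_0=1$ and $H(f_0|M)<\infty$. Let $f_t$ be the energy-conserving solution of the hard-sphere Boltzmann equation*
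$$\partial_tf=2\iint|v-v_*|\,(f'f_*'-ff_*)\,d\omega\,dv_* .$$
*With the hard-sphere constant $\lambda$ of Theorem 1,*
$$H(f_t|M)\le\exp\big(-\lambda\min\{t,t^{5/2}\}\big)\,H(f_0|M).$$

**Theorem 3.** *For the hard-sphere process $V_t$, let $d_N(t)=\sup_{v\in\mathcal S_N}\|\mathbb P_v(V_t\in\cdot)-\sigma_N\|_{TV}$. There are $c,C>0$ such that $d_N(c\log N)\to1$ and $d_N(C\log N)\to0$ as $N\to\infty$.*

The hypothesis $\alpha>0$ is necessary.

**Proposition 4.** *If $\alpha=0$, then for each fixed $t$, $\sup_{F_0}H(F_t)/H(F_0)\to1$ as $N\to\infty$.*

A slow start is also necessary for hard spheres. The bound $e^{-\lambda t}$ for all $t\ge0$ would pass to the Boltzmann equation and contradict [10]. We do not claim that $\lambda$ or $\beta$ is optimal.

### The method

The obstruction to $D\ge\lambda H$ is entropy stored in a few very fast particles. To isolate it, we *reveal* particle $i$ with probability $1-e^{-\theta(1+|v_i|^2)}$. By conservation of energy, the equilibrium law of the unrevealed particles, given the revealed ones, is exactly uniform on a smaller sphere.

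We show that the unrevealed entropy is controlled by $D$, up to a small error. The revealed entropy $H_\theta$ satisfies the transport inequality
$$\big(\partial_t+c\,\theta^{2/(2+\alpha)}\partial_\theta\big)H_\theta(F_t)\le C\,H(F_t).$$
At $\theta=0$ nothing is revealed and $H_\theta=0$. A characteristic can leave $\theta=0$ precisely when $\alpha>0$, and along it the revealed entropy stays small.

Decomposing entropy by revealing coordinates is familiar from [17, 18]. The new ingredients are the energy-dependent rule and the transport inequality.

## 2. Preliminaries

Constants $c,C>0$ depend only on $\alpha$ and $b_0$. Unmarked integrals are against the uniform probability on the sphere at hand, and $\langle v\rangle^2=1+|v|^2$.

Until the last step of Section 5, densities are bounded above and below by positive constants. The evolution preserves such bounds. In heat-flow arguments we may also assume smoothness, by mollification and bounded convergence.

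Set
$$B(x,y)=x\log\frac xy-x+y=\sup_{\phi\in\mathbb R}\{x\phi-y(e^\phi-1)\},\qquad\Phi(x)=B(x,1).$$
Then $H(F)=\int\Phi(F)$. The function $B$ is jointly convex and homogeneous of degree one, and $B(x,y)\ge(\sqrt x-\sqrt y)^2$. If $E$ is a conditional expectation and $G=EG$, then
$$E[B(F,G)]=E[B(F,EF)]+B(EF,G).\tag{1}$$

We need two scalar inequalities:
$$\Phi(x)\le2B(x,y)+(y-1)^2,\tag{2}$$
$$\Phi(x)\le C\,[\Phi(g)+B(g,x)]\qquad\text{if }g\ge\tfrac34x.\tag{3}$$
For (2), take $\phi=\frac12\log x$. This gives
$$2B(x,y)\ge\Phi(x)+(\sqrt x-1)^2-2(y-1)(\sqrt x-1)\ge\Phi(x)-(y-1)^2.$$
For (3) with $x\ge e^2$, convexity gives $\Phi(x)\le\Phi(g)+\frac14x\log x\le\Phi(g)+\frac12\Phi(x)$. For $x\le e^2$, use
$$\Phi(x)\le C(\sqrt x-1)^2\le2C\big[(\sqrt g-1)^2+(\sqrt g-\sqrt x)^2\big].$$

For $S\subset\{1,\dots,N\}$ write $F_S=\mathbb E_{\sigma_N}[F\mid v_S]$, and abbreviate $S\cup\{i\}$ to $Si$. If $n=N-|S|\ge2$, then under $\sigma_N$, given $v_S$, the other velocities are
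$$v_k=u+\sqrt T\,x_k,\qquad x\sim\sigma_n,\tag{4}$$
where $u$ and $T$ are functions of $v_S$ with $|u|^2+T\le N/n$.

For $n\ge3$, one velocity under $\sigma_n$ has Lebesgue density
$$\mu_n(x)=c_n\Big(1-\frac{|x|^2}{n-1}\Big)_+^{(3n-8)/2},\qquad c_n\to(3/2\pi)^{3/2}.\tag{5}$$
The uniform probability on the sphere in $\mathbb R^3$ with centre $m$ and diameter $r$ is
$$(\pi r)^{-1}\,\delta\big(|w-m|^2-r^2/4\big)\,dw.\tag{6}$$

We regard $\mathcal S_n$ as a round sphere in $X_n=\{\sum v_i=0\}$. For a function $G$ on it, put $I(G)=\int|\nabla G|^2/G$ and $Z_G=v\otimes\nabla G-\nabla G\otimes v$. In Hilbert–Schmidt norm, $\|Z_G\|^2=2n|\nabla G|^2$.

The next two lemmas are known in substance; we include the short proofs. The first is the subadditivity of entropy on spheres [19, 20].

**Lemma 5.** *For a probability density $G$ on $\mathcal S_n$, $\sum_iH(G_i)\le4H(G)$.*

*Proof.* Let $\Pi_i$ be the orthogonal projection of $X_n$ with kernel $\{v_i=0\}$. Since $|\Pi_iv|^2=\frac n{n-1}|v_i|^2$, we have $\sum_i\Pi_i\le2$.

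The function $G_i$ is the average of $G$ over the orthogonal group of $\ker\Pi_i$, so $\Pi_i^\perp Z_{G_i}\Pi_i^\perp=0$. The nonnegative quadratic form $\|Z\|^2-\|\Pi_i^\perp Z\Pi_i^\perp\|^2$ is invariant under this group and is at most $\|\Pi_iZ\|^2+\|Z\Pi_i\|^2$. By convexity,
$$2nI(G_i)\le\int\big(\|\Pi_iZ_G\|^2+\|Z_G\Pi_i\|^2\big)/G .$$
Hence $\sum_iI(G_i)\le4I(G)$. Integrate this along the heat flow, which commutes with $G\mapsto G_i$. ∎

The second is Povzner's moment estimate; compare [11, 23]. Let $m_p(v)=N^{-1}\sum|v_i|^p$.

**Lemma 6.** *For $0<\alpha\le2$ and $0<t\le1$, $\ e^{tL}m_4\le Ct^{-2/\alpha}$ on $\mathcal S_N$.*

*Proof.* A collision changes $|v_i|^4+|v_j|^4$ by $2|v_i|^2|v_j|^2-2|v_i'|^2|v_j'|^2$. With $E=|v_i|^2+|v_j|^2$,
$$4|v_i'|^2|v_j'|^2=E^2-\big(r_{ij}(v_i+v_j)\cdot\omega\big)^2,\qquad r_{ij}|v_i+v_j|\le E.$$
So the mean change is at most $2|v_i|^2|v_j|^2-\frac{b_0}3(|v_i|^4+|v_j|^4)$. Now use $\frac12|v_i|^\alpha-|v_j|^\alpha\le r_{ij}^\alpha\le2|v_i|^\alpha+2|v_j|^\alpha$ and $m_\alpha\le m_2=1$:
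$$Lm_4\le C(m_{2+\alpha}+m_4)-c\,m_{4+\alpha}\le C-c'm_{4+\alpha}\le C-c'm_4^{1+\alpha/2}.$$
The last step is Jensen's inequality for the weights $|v_i|^2/N$. Thus $y(t)=e^{tL}m_4(v)$ satisfies $y'\le C-c'y^{1+\alpha/2}$, which gives the claim. ∎

## 3. An entropy inequality with quadratic weights

For $|A|\ge2$ let $Q_AF=F_{A^c}$. This operator resamples the particles of $A$, keeping their momentum and energy fixed. In particular $Q_{ij}F=\int F'\,d\omega$. With $\bar v_A$ the mean velocity in $A$, put
$$d_A=B(F,Q_AF),\qquad e_A=\sum_{i\in A}|v_i-\bar v_A|^2=\frac1{|A|}\sum_{\{i,j\}\subset A}r_{ij}^2 .$$
Note that $e_A$ is a function of $v_{A^c}$.

**Proposition 7.** *There is a universal constant $C$ such that for every $A$ with $|A|\ge2$,*
$$Q_A[e_Ad_A]\le C\sum_{\{i,j\}\subset A}Q_A[r_{ij}^2d_{ij}].\tag{7}$$

By (4) and homogeneity, it suffices to prove, for probability densities on $\mathcal S_n$, that
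$$nH(F)\le C\,\mathcal D,\qquad\mathcal D:=\sum_{i<j}\int r_{ij}^2d_{ij}.$$
This is trivial for $n=2$. It is the momentum-conserving analogue of Villani's theorem [5], and Step 2 adapts his heat-flow argument. Applied to pairs, that argument degenerates at collinear configurations, so we apply it to triples.

*Proof. Step 1: $n=3$.* For $\{i,j,k\}=\{1,2,3\}$ let $E_k=Q_{ij}=\mathbb E[\,\cdot\mid v_k]$. We have $r_{ij}=r(v_k)$, where $r(y)=\sqrt{6-3|y|^2}$. Put $\chi=\mathbf 1_{\{r\ge1\}}$, $\chi_k=\chi(v_k)$, and
$$K_k=\chi_kE_k+(1-\chi_k),\qquad K=(K_1K_2K_3)^2 .$$
Each $K_k$ is a conditional expectation. By (1) and convexity,
$$\int B(F,K_kG)\le\int B(F,K_kF)+\int B(F,G).$$
(Inequalities of this type are used in [21].) Iterating gives
$$\int B(F,KF)\le2\sum_k\int\chi_kB(F,E_kF)\le2\mathcal D.\tag{8}$$

We claim that $K$ is bounded from $L^1$ to $L^2$. Since $\sum r_{ij}^2=9$, the triangle inequality shows that at most one $r_{ij}$ is less than 1. So when $K$ is expanded, every term with two adjacent factors of the form $1-\chi_k$ vanishes.

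Each remaining term has at least three factors $\chi_kE_k$, and successive ones have different indices. All factors preserve positivity and contract every $L^p$. After bounding the factors $1-\chi_k$ by 1, it is therefore enough to treat $\chi_kE_k\chi_lE_l\chi_mE_m$ with $k\ne l$ and $l\ne m$.

Given $v_k=y$, the velocity $w=v_l$ is uniform on the sphere of diameter $r(y)$ defined by
$$q(y,w):=|y|^2+y\cdot w+|w|^2-\tfrac32=0.$$
On that sphere $q(z,w)=(z-y)\cdot w+|z|^2-|y|^2$. By Archimedes' theorem, this is uniform on an interval of length $r(y)|z-y|$. For $G\ge0$ write $E_mG=h(v_m)$. Then (6) gives
$$\chi_kE_k\chi_lE_l\chi_mE_mG=\chi(y)\int\chi(z)h(z)\,\mathbb E_w\frac{\chi(w)\,\delta(q(z,w))}{\pi r(w)}\,dz\le\int\frac{\chi(z)h(z)}{\pi|z-y|}\,dz .$$
By (5), $\mu_3$ is proportional to $r$, so $\int\chi h\,dz\le C\|G\|_1$. Also $\sup_z\int|z-y|^{-2}\mu_3(y)\,dy<\infty$. Minkowski's inequality proves the claim.

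By (2), (8) and the claim,
$$H(F)\le4\mathcal D+\|K(F-1)\|_2^2\le4\mathcal D+C\|F-1\|_1^2\le4\mathcal D+C\operatorname{Var}(\sqrt F).$$
The spectral gap theorem of [4] for $N=3$, $\alpha=2$, $b\equiv1$ states that $\operatorname{Var}(f)\le C\sum_{i<j}\int r_{ij}^2(f-Q_{ij}f)^2$. Since
$$Q_{ij}\big[(\sqrt F-Q_{ij}\sqrt F)^2\big]\le Q_{ij}\big[(\sqrt F-\sqrt{Q_{ij}F})^2\big]\le Q_{ij}d_{ij},$$
we get $\operatorname{Var}(\sqrt F)\le C\mathcal D$. This proves (7) for $|A|=3$.

*Step 2: $n\ge4$.* Let $A$ range over triples. Let $\Pi_A$ be the orthogonal projection onto the six-dimensional space of vectors in $X_n$ supported in $A$. Then $e_A=|\Pi_Av|^2$, and $Q_A$ is the average over the orthogonal group of that space. We first show that
$$\sum_A\|\Pi_AZ\Pi_A\|^2\ge\frac n{18}\|Z\|^2\qquad\text{for }Z\in X_n\otimes X_n.\tag{9}$$
By treating each pair of spatial components separately, we may take $Z$ to be an $n\times n$ matrix with zero row and column sums. Then $\Pi_A=\frac13\sum_{\{i,j\}\subset A}\delta_{ij}\delta_{ij}^{\mathsf T}$, where $\delta_{ij}$ is the difference of the $i$th and $j$th basis vectors. Any two intersecting pairs lie in a common triple, so the left side of (9) is at least
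$$\frac1{18}\sum_{i,j,k}(\delta_{ij}^{\mathsf T}Z\delta_{ik})^2=\frac1{18}\sum_i\sum_{j,k}(Z_{jk}-Z_{ji}-Z_{ik}+Z_{ii})^2 .$$
The array $(Z_{jk})$ is orthogonal to functions of $j$ alone and of $k$ alone. Each inner sum is therefore at least $\|Z\|^2$, which proves (9).

Let $\nabla^A$ be the component of the gradient tangent to the orbits of the group defining $Q_A$. Then $\|\Pi_AZ_G\Pi_A\|^2=2e_A|\nabla^AG|^2$, so (9) gives
$$\sum_Ae_A|\nabla^AG|^2\ge\frac{n^2}{18}|\nabla G|^2.\tag{10}$$

Let $G=e^{s\Delta}F$ be the heat flow on $\mathcal S_n$. The function $Q_AG$ also solves the heat equation, and $\nabla^AQ_AG=0$. Hence
$$(\partial_s-\Delta)B(G,Q_AG)=-G\Big|\nabla\log\frac G{Q_AG}\Big|^2\le-\frac{|\nabla^AG|^2}G .$$
In particular $\int B(G,Q_AG)\le\int d_A$ for all $s$. Multiply the display by $e_A$, use $\Delta e_A=12-\frac{6(n-1)}ne_A\le12$, and integrate:
$$\int_0^1\!\!\int e_A\frac{|\nabla^AG|^2}G\,ds\le\int(e_A+12)\,d_A .$$
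The Ricci curvature of $\mathcal S_n$ is $(3n-5)/n\ge1$. The Bakry–Émery theorem gives $H(e^{s\Delta}F)\le e^{-2s}H(F)$, so $H(F)\le2\int_0^1I(G)\,ds$. Together with (10),
$$n^2H(F)\le36\sum_A\int(e_A+12)\,d_A.\tag{11}$$

Step 1 gives $\sum_A\int e_Ad_A\le Cn\mathcal D$. Dividing (7) for triples by $e_A$, and using $r_{ij}^2\le2e_A$, also gives
$$\sum_A\int d_A\le Cn\sum_{i<j}\int d_{ij}.$$
Finally, $\sum_{A\ni i,j}e_A\ge\frac13\sum_kr_{ik}^2\ge n/3$, and (1) gives $\int e_Ad_{ij}\le\int e_Ad_A$ for $i,j\in A$. Therefore
$$n\sum_{i<j}\int d_{ij}\le9\sum_A\int e_Ad_A\le Cn\mathcal D .$$
So the right side of (11) is at most $Cn\mathcal D$. ∎

## 4. Revealing the fast particles

Let $a_i=\langle v_i\rangle^2$, so that $\sum a_i=2N$ and $a_i\le N$. Given $v$, include each $i$ in a random set $S$ independently with probability $1-e^{-\theta a_i}\le\theta a_i$. The probability of a given set is
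$$p_S=e^{-2N\theta}\prod_{i\in S}z(v_i),\qquad z(w)=e^{\theta\langle w\rangle^2}-1\ge\theta\langle w\rangle^2.$$
**This depends only on $v_S$.** Define
$$H_\theta(F)=\sum_S\int p_S\,\Phi(F_S),\qquad J_q=\sum_S\sum_{i\notin S}\int p_S\,\langle v_i\rangle^qB(F_{Si},F_S).$$

Apply Lemma 5 conditionally on $v_S$, and then (1). For any nonnegative functions $\psi_S$ of $v_S$ we obtain
$$\sum_S\sum_{i\notin S}\int p_S\psi_S\,B(F_{Si},F_S)\le4H(F)\,\sup_v\sum_Sp_S\psi_S .\tag{12}$$
In particular $J_0\le4H(F)$.

### 4.1 The unrevealed entropy

**Lemma 8.** *For $\theta>0$,*
$$H(F)\le H_\theta(F)+C\theta^{\alpha/2-1}D(F)+C\theta\int m_4\,\Phi(F).$$

*Proof.* By (1), $H-H_\theta=\sum_S\int p_SB(F,F_S)$. Let $\Omega_S=\{\sum_{i\in S}a_i\le N/4\}$, an event determined by $v_S$. Markov's inequality and $m_4\ge1$ give
$$\sum_Sp_S\mathbf 1_{\Omega_S^c}\le\frac4N\sum_i\theta a_i^2\le C\theta m_4 .$$
By (1), the sets $\Omega_S^c$ therefore contribute at most $C\theta\int m_4\Phi(F)$.

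On $\Omega_S$ we have $|S|\le N/4$, $\sum_S|v_i|^2\le N/4$ and $|\sum_Sv_i|\le N/8$. Hence $e_{S^c}\ge\frac34N-\frac1{48}N\ge N/2$. By (7), the sets $\Omega_S$ contribute at most
$$\frac CN\sum_S\sum_{\{i,j\}\subset S^c}\int p_Sr_{ij}^2d_{ij}=\frac CN\sum_{i<j}\int e^{-\theta(a_i+a_j)}r_{ij}^2d_{ij}\le\frac{C\theta^{\alpha/2-1}}N\sum_{i<j}\int r_{ij}^\alpha d_{ij},$$
where we used $a_i+a_j\ge r_{ij}^2/2$. Finally, reversibility and convexity give
$$D(F)=\frac2{N-1}\sum_{i<j}\iint r_{ij}^\alpha\,b\,B(F,F')\,d\omega\ge\frac{2b_0}{N-1}\sum_{i<j}\int r_{ij}^\alpha d_{ij}.\qquad∎$$

### 4.2 The two derivatives of the revealed entropy

In the next definitions, $(i,j)$ runs over ordered pairs of distinct indices outside $A$:
$$\mathcal R=\frac2{N-1}\sum_A\sum_{(i,j)}\int p_A\,r_{ij}^\alpha\,z(v_i)\,B(F_{Aij},F_{Ai}),$$
$$\mathcal G=\frac{2b_0}{N-1}\sum_A\sum_{(i,j)}\iint p_A\,r_{ij}^\alpha\,z(v_i')\,B(F_{Aij},F_{Ai}')\,d\omega .$$

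**Lemma 9.** *We have $\partial_\theta H_\theta=J_2$ and, along the Kac evolution, $\partial_tH_\theta\le\mathcal R-\mathcal G$.*

*Proof.* We have $\partial_\theta p_S=\sum_{i\in S}a_ip_{S\setminus i}-\sum_{i\notin S}a_ip_S$. Therefore
$$\partial_\theta H_\theta=\sum_S\sum_{i\notin S}\int p_Sa_i\,[\Phi(F_{Si})-\Phi(F_S)]=J_2+\sum_S\int p_S\Big(\sum_{i\notin S}a_i\Big)(F-F_S)\log F_S .$$
The last sum vanishes, because $\sum_{i\notin S}a_i$ is a function of $v_S$.

By self-adjointness and $\int L(p_SF_S)=0$,
$$\partial_tH_\theta=\sum_S\int\big[F\,L(p_S\log F_S)-L(p_SF_S)\big].$$
Fix a colliding pair $\{i,j\}$ and a set $A$ containing neither index. Group the four sets $S$ with $A\subset S\subset Aij$. In their terms we may replace $F$ by $g=F_{Aij}$.

The sum of the four weights $p_S$ is $p_Ae^{\theta(a_i+a_j)}$, which the collision preserves. Since $g\log y-y=g\log g-g-B(g,y)$, the group contributes exactly
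$$\frac2{N-1}\iint r_{ij}^\alpha\,b\sum_{A\subset S\subset Aij}\big[p_SB(g,F_S)-p_S'B(g,F_S')\big]\,d\omega .$$
The term $S=A$ vanishes. The term $S=Aij$ is nonpositive, since $B(g,g)=0$. The terms $S=Ai$ and $S=Aj$, summed over $A$ and over pairs, are at most $\mathcal R-\mathcal G$. ∎

### 4.3 A fast particle loses its entropy quickly

On $\mathcal S_n\times S^2$, with velocities denoted by $x_k$, define the event
$$\Gamma_{ij}=\Big\{|x_j|\le2,\quad\tfrac14\le\frac{|x_i'-x_j|}{|x_i-x_j|}\le\tfrac13\Big\}.$$
By the triangle inequality,
$$|x_i|/8\le|x_i'|\le|x_i|/2\qquad\text{on }\Gamma_{ij}\cap\{|x_i|\ge20\}.\tag{13}$$

**Lemma 10.** *Let $G$ be a probability density on $\mathcal S_n$, and let $0\le\psi(x)\le|x|^4\mathbf 1_{\{|x|\ge20\}}$. For each $i$,*
$$\int\psi(x_i)\Phi(G_i)\le\frac C{n-1}\sum_{j\ne i}\iint_{\Gamma_{ij}}\psi(x_i)\big[B(G_{ij},G_i)+B(G_{ij},G_i')\big]\,d\omega+C\,H(G_i).$$

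*Proof.* Since $|x_i|^2\le n-1$, we may assume $n>400$. Fix $x_i=x$ with $|x|\ge20$ and $\tau:=1-|x|^2/(n-1)>0$.

Let $\mathbb E_x$ denote expectation when the configuration has law $\sigma_n(\cdot\mid x_i=x)$, and $j\ne i$ and $\omega$ are chosen independently and uniformly. Write $\Gamma=\Gamma_{ij}$. The square of the ratio in the definition of $\Gamma$ is uniform on $[0,1]$. In every configuration, at least three quarters of the indices $j\ne i$ satisfy $|x_j|\le2$. So, given the configuration, $\Gamma$ has probability between $\frac34\kappa$ and $\kappa$, where $\kappa=7/144$. Consequently
$$g:=\mathbb E_x[G_{ij}\mid\Gamma]=\mathbb E_x[G\mid\Gamma]\ge\tfrac34G_i(x).$$
Put $y=\mathbb E_x[G_i'\mid\Gamma]$. By (3), (2) and Jensen's inequality,
$$\Phi(G_i(x))\le C\,\mathbb E_x\Big[\mathbf 1_\Gamma\big(B(G_{ij},G_i)+B(G_{ij},G_i')\big)\Big]+C(y-1)^2.\tag{14}$$

It remains to estimate $y-1$. Given $x_i=x$, formula (4) holds with $T=n\tau/(n-1)$. By (5), $w=x_j$ then has density at most $C\tau^{-3/2}$. Given $w$, formula (6) shows that $x'=x_i'$ has law
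$$(\pi|x-w|)^{-1}\,\delta\big((x'-x)\cdot(x'-w)\big)\,dx'.$$
Integrate over $|w|\le2$. The delta function restricts $w$ to a plane and produces a factor $|x'-x|^{-1}$. On $\Gamma$, both $|x-w|$ and $|x'-x|$ exceed 1. So, conditionally on $\Gamma$, the density of $x'$ is at most $C\tau^{-3/2}\mathbf 1_{\{|x'|\le|x|/2\}}$.

Let $k=(3n-8)/2$. Since $1-s/4\ge(1-s)^{1/4}$ on $[0,1]$, we have $\mu_n(x')\ge c\tau^{k/4}$ for $|x'|\le|x|/2$. By Pinsker's inequality,
$$(y-1)^2\le C\tau^{-3-k/2}\|G_i-1\|_1^2\le C\tau^{-3-k/2}H(G_i).$$
Multiply (14) by $\psi(x)\mu_n(x)$ and integrate. Since $k/2-3\ge(n-1)/2$, the last term contributes at most
$$CH(G_i)\int|x|^4\tau_+^{k/2-3}\,dx\le CH(G_i)\int|x|^4e^{-|x|^2/2}\,dx.\qquad∎$$

### 4.4 The transport inequality

**Proposition 11.** *There is $c_1>0$ such that for $0<\theta\le1/16$,*
$$\big(\partial_t+c_1\theta^{2/(2+\alpha)}\partial_\theta\big)H_\theta(F_t)\le C\,H(F_t).$$

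*Proof.* Write $H=H(F_t)$. We first show that
$$\theta J_{2+\alpha}\le C(\mathcal R+\mathcal G)+CH.\tag{15}$$
Call the revealed set $A$, and split $J_{2+\alpha}$ into three parts.

(a) The part where $|v_i|<30$ is at most $CJ_0\le CH$.

(b) For every $v$, Chernoff's bound gives
$$\sum_{|A|>N/2}p_A\le e^{-N/2+2(e-1)N\theta}\le e^{-N/4}.$$
Since $\langle v_i\rangle^{2+\alpha}\le N^2$, (12) bounds the part where $|A|>N/2$ by $4N^2e^{-N/4}H\le CH$.

(c) In the remaining part $|A|\le N/2$ and $|v_i|\ge30$, which forces $N>900$. Condition on $v_A$ and use (4), with $n\ge N/2$ and $|u|^2+T\le2$. Then $|v_i|\ge30$ implies $|x_i|\ge20$. So Lemma 10 applies to $G=F/F_A$ with
$$\psi(x_i)=c\,\langle v_i\rangle^{2+\alpha}\mathbf 1_{\{|v_i|\ge30\}}.$$
On $\Gamma_{ij}\cap\{|v_i|\ge30\}$ we have $|v_j|\le3\sqrt2$, hence $r_{ij}\ge|v_i|/2$. By (13), also $|v_i'|\ge(|v_i|-\sqrt2)/8-\sqrt2\ge|v_i|/16$. On this set, therefore,
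$$\theta\,\psi(x_i)\le C\,r_{ij}^\alpha\min\{z(v_i),z(v_i')\}.$$
Multiply the inequality of Lemma 10 by $\theta p_AF_A$, integrate over $v_A$, and sum over $A$ and $i$. By homogeneity of $B$, this part of $\theta J_{2+\alpha}$ is at most $C(\mathcal R+\mathcal G)+C\theta J_0$. This proves (15).

Next we bound $\mathcal R$. Setting $S=Ai$,
$$\mathcal R=\sum_S\sum_{j\notin S}\int p_S\Big(\frac2{N-1}\sum_{i\in S}r_{ij}^\alpha\Big)B(F_{Sj},F_S).$$
For any $\varepsilon>0$, the factor in parentheses is at most
$$16+8\frac{|S|}N\langle v_j\rangle^\alpha\le16+8\varepsilon\theta\langle v_j\rangle^{2+\alpha}+\frac{8|S|}{\varepsilon\theta N}.$$
To see the last inequality, distinguish whether $\varepsilon\theta\langle v_j\rangle^2\ge1$. Since $\sum_Sp_S|S|\le2\theta N$, (12) yields
$$\mathcal R\le8\varepsilon\theta J_{2+\alpha}+C(1+\varepsilon^{-1})H.\tag{16}$$

Fix $\varepsilon$ small. Lemma 9, (15) and (16) give
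$$\partial_tH_\theta\le2\mathcal R-(\mathcal R+\mathcal G)\le-c_1\theta J_{2+\alpha}+CH .$$
Finally, $\theta^{2/(2+\alpha)}\langle v\rangle^2\le1+\theta\langle v\rangle^{2+\alpha}$. So $\theta^{2/(2+\alpha)}\partial_\theta H_\theta\le4H+\theta J_{2+\alpha}$, and the proposition follows. ∎

## 5. Proof of Theorem 1

Let $h(t)=H(F_t)$, so that $h'=-D(F_t)\le0$. The function
$$\theta(t)=\Big(\frac{c_1\alpha t}{2+\alpha}\Big)^{1+2/\alpha}$$
solves $\theta'=c_1\theta^{2/(2+\alpha)}$ with $\theta(0)=0$. The map $(t,\theta)\mapsto H_\theta(F_t)$ is $C^1$ and vanishes at $\theta=0$. For $t\le1$ with $\theta(t)\le1/16$, Proposition 11 therefore gives
$$H_{\theta(t)}(F_t)\le Ct\,h(0).$$
By Jensen's inequality, $\Phi(F_t)\le e^{tL}\Phi(F_0)$. By self-adjointness and Lemma 6,
$$\theta(t)\int m_4\Phi(F_t)\le\theta(t)\int\Phi(F_0)\,e^{tL}m_4\le Ct\,h(0).$$
Also $\theta(t)^{\alpha/2-1}=Ct^{-\beta}$. Insert these three facts in Lemma 8. For some $t_1=t_1(\alpha,b_0)\in(0,1]$ we obtain
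$$h(t)\le\tfrac14h(0)-Ct^{-\beta}h'(t),\qquad0<t\le t_1 .$$
Grönwall's lemma, applied to $h-\frac14h(0)$, yields
$$h(t)\le\big(\tfrac14+\tfrac34e^{-ct^{1+\beta}}\big)h(0)\le e^{-c't^{1+\beta}}h(0),\qquad0\le t\le t_1 .$$
Iterating over intervals of length $t_1$ proves the theorem for densities bounded above and below.

For general $F_0$ of finite entropy, truncate it to $[1/k,k]$ and normalize. The truncations converge to $F_0$ in $L^1$, and their entropies converge to $H(F_0)$. The semigroup is continuous on $L^1$ and $H$ is lower semicontinuous, so the bound passes to the limit. ∎

## 6. The Boltzmann equation, and the case $\alpha=0$

**Proof of Theorem 2.** We use propagation of chaos for hard spheres [22, 23] in the following form. Suppose the empirical measures of random initial states in $\mathcal S_N$ converge weakly in probability to $f_0$, where $\int|v|^2f_0=1$. Then the empirical measures at time $t$ converge weakly in probability to $f_t$.

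No higher moment of $f_0$ is needed here. The usual martingale estimate shows that limit points solve the weak equation. Lemma 6 prevents loss of energy, and energy-conserving measure solutions are unique [14, Part I].

Write a point of $(\mathbb R^3)^N$ as $(U+\sqrt T\,v_i)_{i\le N}$ with $v\in\mathcal S_N$. Under $M^{\otimes N}$, the vector $v$ has law $\sigma_N$ and is independent of $(U,T)$, and $(U,T)\to(0,1)$ in probability.

Let $F_0^N\sigma_N$ be the law of $v$ under $f_0^{\otimes N}$. Relative entropy decreases under maps, so $H(F_0^N)\le NH(f_0|M)$. By the law of large numbers, the empirical measure of $v$ tends to $f_0$.

Let $V_t$ have law $F_t^N\sigma_N$, and take $(U,T)$ independent of $V_t$, with its law under $M^{\otimes N}$. The vector $(U+\sqrt T\,V_{t,i})_i$ is exchangeable, and its entropy relative to $M^{\otimes N}$ is $H(F_t^N)$. Its first marginal $g_N$ converges weakly to $f_t$. Superadditivity of entropy relative to a product measure, and then Theorem 1, give
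$$H(g_N|M)\le N^{-1}H(F_t^N)\le e^{-\lambda\min\{t,t^{5/2}\}}H(f_0|M).$$
Lower semicontinuity finishes the proof. ∎

**Proof of Proposition 4.** For fixed $k$,
$$\sigma_N\Big(\sum_{i\le k}|v_i|^2\ge N/2\Big)=2^{-3N/2+o(N)}.$$
Indeed, up to a factor $1+O(k/N)$, the variable $N^{-1}\sum_{i\le k}|v_i|^2$ has the Beta$\big(\frac{3k}2,\frac{3(N-1-k)}2\big)$ law. Let $F_0$ be uniform on $\{|v_1|^2\ge N/2\}$. Then $H(F_0)\sim\frac32N\log2$.

Start with the set $I_0=\{1\}$, and add a particle whenever it collides with a member. The energy of $I_t$ never decreases, and $\mathbb E|I_t|\le e^{2t}$ because $\alpha=0$. Let $E$ be the event that some $k$ particles carry energy at least $N/2$. At time $t$ it has probability at least $1-e^{2t}/k$, whereas $\sigma_N(E)\le N^k2^{-3N/2+o(N)}$. Hence, for $k>e^{2t}$,
$$H(F_t)\ge(1-e^{2t}/k)\log\frac1{\sigma_N(E)}-\log2\ge\big(1-e^{2t}/k-o(1)\big)H(F_0).$$
Let $N\to\infty$ and then $k\to\infty$. ∎

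## 7. Proof of Theorem 3

**Lower bound.** Start with all $|v_i|=1$. A particle that has not yet collided does so at rate at most 4. So the number $U_t$ of such particles drops by 1 or 2, at total rate at most $4U_t$. The drift of $(3+U_t)^{-1}$ is then at most $8(3+U_t)^{-1}$, which gives $\mathbb P(U_t=0)\le3e^{8t}/N$. The event that some particle has its initial velocity is $\sigma_N$-null. Any $c<1/8$ therefore works.

**Upper bound.** A point mass has infinite entropy. We show that after time $O(\log N)$, outside an event of small probability, the entropy is polynomial in $N$. All estimates are uniform in the starting point.

Realize a collision of the pair $e=\{i,j\}$ by applying a Haar-distributed $R\in SO(3)$ to $v_i-v_j$, keeping $v_i+v_j$ fixed. This is a linear isometry of $X_N$.

*Step 1: the velocities spread out.* Fix four balls of small radius $r_0$, centred at the vertices of a regular tetrahedron. Choose $r_0$ so that any four points, one from each ball, are more than $2r_0$ apart and form a uniformly nondegenerate tetrahedron. Let $2c_0$ be the least $M$-measure of the concentric balls of radius $r_0/2$. Call $v$ *spread* if each of the four balls of radius $r_0$ contains at least $c_0N$ velocities.

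Let $\tilde V_0$ be uniform on the points of $\mathcal S_N$ within distance $N^{-2}$ of $V_0$. Its entropy is $O(N\log N)$. By Theorem 1 and Pinsker's inequality, the law of $\tilde V_{t_0}$ is within $o(1)$ of $\sigma_N$ in total variation, for $t_0=C\log N$.

Couple $V$ and $\tilde V$ to use the same pairs and rotations for as long as possible. Their distance is preserved while the coupling lasts, so it fails at rate at most $2/N$. Under $\sigma_N$ the empirical measure tends to $M$. Hence $V_{t_0}$ is spread with probability $1-o(1)$. By the Markov property, the same holds for $V_t$, uniformly in $t\ge t_0$.

*Step 2: many collisions randomize a new direction.* Let $\Xi_{e,\ell}$ generate the rotation of the relative velocity of $e=\{i,j\}$ about the $\ell$th coordinate axis. Then $\langle\Xi_{e,\ell}v,\xi\rangle$ is the $\ell$th component of $\frac12(v_i-v_j)\times(\xi_i-\xi_j)$.

Let $W\subset T_v\mathcal S_N$ be a subspace of dimension $k\ge1$. Call $e$ *useful* if, for some $\ell$, the projection of $\Xi_{e,\ell}v$ on $W$ has norm at least $1/N$. If $e$ is not useful, then
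$$|(v_i-v_j)\times(\xi_i-\xi_j)|\le4/N\qquad\text{for all unit }\xi\in W.\tag{17}$$
Call a useful pair with $r_{ij}\ge r_0$ an *edge*. We claim that if $v$ is spread and $N$ is large, there are at least $\varepsilon kN$ edges, for a universal $\varepsilon>0$.

Suppose not. Choose one particle uniformly from each ball, and call these four the anchors. The expected number of edges meeting an anchor is at most $2\varepsilon k/c_0$. The expected number joining two anchors is at most $3\varepsilon/c_0^2$. For small $\varepsilon$ we can therefore choose anchors, labelled $1,\dots,4$, with no edge between them and with a set $E$ of neighbours satisfying $3|E|<k$.

For $\xi\in W$ set
$$\zeta_i=\xi_i-\xi_1-\rho\,(v_i-v_1),\qquad\rho=(\xi_2-\xi_1)\cdot(v_2-v_1)/r_{12}^2 .$$
This is linear in $\xi$, so some unit $\xi\in W$ has $\zeta_i=0$ for all $i\in E$. The cross products in (17) are unchanged when $\xi$ is replaced by $\zeta$.

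We have $\zeta_1=0$ and $\zeta_2\perp v_2-v_1$, so (17) gives $|\zeta_2|\le C/N$. Applying (17) against anchors 1 and 2 then gives $|\zeta_3|,|\zeta_4|\le C/N$.

For any other $i\notin E$, at least three anchors $l$ have $r_{il}\ge r_0$. These pairs are not useful, so $|(v_i-v_l)\times\zeta_i|\le C\langle v_i\rangle/N$. Subtracting these cross products, and using that three anchors form a nondegenerate triangle, gives $|\zeta_i|\le C\langle v_i\rangle/N$.

Thus $|\zeta|\le CN^{-1/2}$. But $\sum\xi_i=0$ and $\xi\perp v$ imply $\langle\zeta,\xi\rangle=1$. This contradiction proves the claim.

*Step 3: all directions are randomized.* At time $t_0$ set $W=T_{V_{t_0}}\mathcal S_N$, which has dimension $d=3N-4$. Update $W$ at each later collision, from state $v$, as follows. If the pair is useful, first replace $W$ by $W\cap(\Xi_{e,\ell}v)^\perp$, using the least admissible $\ell$. Then, in all cases, transport $W$ by the rotation of the collision.

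By Step 2, $\dim W$ drops by one at rate at least $c\dim W$ while the state is spread. Hence
$$\dim W_t\,\exp\Big(c\int_{t_0}^t\mathbf 1_{\{V_u\text{ spread}\}}\,du\Big)$$
is a supermartingale. Let $s=C\log N$ with $C$ large. By Step 1 and Markov's inequality, with probability $1-o(1)$ the state is spread for at least half of $[t_0,t_0+s]$. The total collision rate is at most $2N$. So the following event $\Omega$ has probability $1-o(1)$: $W_{t_0+s}=\{0\}$, and at most $N^2$ collisions occur in $[t_0,t_0+s]$.

*Step 4: a density bound.* Condition on $V_{t_0}$. Each pair collides at rate at most 4. So the sequence of pairs and rotations $(e_1,R_1),\dots,(e_m,R_m)$ has density at most $(4s)^m/m!\le e^{4s}$ with respect to counting measure times Haar measure.

Fix the pairs, the positions of the $d$ useful collisions, and their axes. On $\Omega$ there are at most $e^{CN^2\log N}$ choices. Let $\mathcal A\subset SO(3)^m$ be the set of rotation sequences that produce these data.

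For $\phi\in(\mathbb R/2\pi\mathbb Z)^d$, obtain $R\cdot\phi$ from $R=(R_1,\dots,R_m)$ by preceding the $k$th useful rotation with a rotation through $\phi_k$ about its selected axis. This action preserves Haar measure. Let $\Psi_R(\phi)\in\mathcal S_N$ be the resulting final state.

If $R\cdot\phi\in\mathcal A$, the partial derivatives of $\Psi_R$ at $\phi$ are the selected vectors $\Xi_{e,\ell}v$, transported to the final state. By construction, each is at distance at least $1/N$ from the span of the earlier ones. So the Jacobian is at least $N^{-d}$.

The map $\Psi_R$ is a polynomial of degree at most $d$ in the variables $\cos\phi_k,\sin\phi_k$. Given a target point, apply Bézout's theorem to the $d$ tangential components of $\Psi_R$ at that point and the $d$ circle equations. The point has at most $(2d)^d$ preimages with nonzero Jacobian. The area formula now gives, for Borel $U\subset\mathcal S_N$,
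$$\operatorname{Leb}\{\phi:R\cdot\phi\in\mathcal A,\ \Psi_R(\phi)\in U\}\le(2dN)^d\operatorname{area}(U)\le e^{CN\log N}\sigma_N(U).$$
Average over $R$, sum over the discrete data, and average over $V_{t_0}$:
$$\mathbb P(\Omega,\ V_{t_0+s}\in U)\le e^{CN^2\log N}\sigma_N(U).$$

So the law of $V_{t_0+s}$ given $\Omega$ has entropy $O(N^2\log N)$. By the Markov property, Theorem 1 and Pinsker's inequality, a further time $C\log N$ brings it within $o(1)$ of $\sigma_N$ in total variation. Since $\mathbb P(\Omega)\to1$, the theorem follows. ∎
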